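\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}

\title[Compression and loss of continuity]{Compression and loss of continuity for the compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen, Pan and Zhu proved that an isentropic $\gamma$-law gas has a global classical solution exactly when its initial data contain no compression. How much regularity does compression really destroy? For the p-system with a strictly convex pressure, we find the threshold. Among weak solutions with modulus of continuity
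\[
\exp\Big(-K\sqrt{\log(1/h)\,\log\log(1/h)}\Big),
\]
subject to no entropy condition, the same criterion holds if $K>1/\sqrt2$ and fails if $K<1/\sqrt2$. For the full Euler equations with the entropy inequality, we show that no modulus is needed: every continuous entropy solution with $C^1$ data is locally Lipschitz. Thus every gradient blowup at a finite point, however degenerate, forces all entropy solutions which continue the flow to be discontinuous.
\end{abstract}

\maketitle

\section{Introduction}

In Lagrangian coordinates, the one-dimensional flow of an inviscid gas is governed by
\begin{equation}\label{euler}
\tau_t-u_x=0,\qquad u_t+p_x=0,\qquad \Big(\frac12u^2+\mathcal E\Big)_t+(up)_x=0 .
\end{equation}
Here $\tau>0$ is the specific volume and $u$ is the velocity. For a polytropic gas with entropy $S$, the pressure and the internal energy are
\begin{equation}\label{poly}
p=K_0e^{S/c_v}\tau^{-\gamma},\qquad \mathcal E=\frac{p\tau}{\gamma-1},\qquad \gamma>1,
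\end{equation}
with constants $K_0,c_v>0$. An \emph{entropy solution} is a weak solution with $S_t\ge0$. Isentropic flow is modeled by the p-system
\begin{equation}\label{ps}
\tau_t-u_x=0,\qquad u_t+p(\tau)_x=0,
\end{equation}
whose sound speed and Riemann invariants are
\[
c=\sqrt{-p'(\tau)},\qquad s=u+\int_\tau^1c\,d\tau,\qquad r=u-\int_\tau^1c\,d\tau .
\]
The data are said to contain compression if $s_0$ or $r_0$ fails to be nondecreasing.

For small data, the works of Lax \cite{Lax}, John \cite{John} and Liu \cite{Liu} show that compression makes the gradient blow up. For large data the density may decay to zero, which weakens the nonlinearity. Chen, Pan and Zhu \cite[Theorem 2.3]{CPZ} overcame this difficulty. Using also a result of Lin \cite{Lin}, they proved that for the $\gamma$-law, and for bounded $C^1$ data with $\inf\tau_0>0$, system \eqref{ps} has a global classical solution if and only if there is no initial compression. They also treated general pressures under a condition on $p'''$, and proved blowup for \eqref{euler} when the compression exceeds an explicit strength. Later, Chen \cite{Chen} obtained the optimal density bound for isentropic flow, Zheng \cite{Zheng} considered general non-isentropic pressures, and Chen, Chen and Zhu \cite{CCZ} allowed a far-field vacuum.

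All these results concern derivatives, while the expected singularity is a discontinuity. A shock can be constructed at a nondegenerate first blowup point; see Lebaud \cite{Lebaud} and the discussion in \cite{CCZ}. Such a construction neither covers degenerate points nor excludes other, continuous, continuations. For scalar laws, continuous weak solutions are constant along characteristics, see Dafermos \cite{Daf06}. Systems can behave differently. Chen, Vasseur and Yu \cite{CVY} constructed non-unique continuous solutions for a class of $2\times2$ systems, which does not contain \eqref{ps}. Cheng, Faile and Krupa \cite{CFK} excluded this phenomenon for H\"older exponents above $1/2$, and entropies are conserved for exponents above $1/3$ \cite{CET,BGSTW}. For convex integration in the presence of a convex entropy, see Krupa \cite{Krupa}.

The purpose of this paper is to find how far below $C^1$ the criterion of \cite{CPZ} remains true. The answer involves the moduli of continuity
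\begin{equation}\label{mod}
\omega_K(h)=\exp\Big(-K\sqrt{\log(1/h)\,\log\log(1/h)}\Big),\qquad 0<h\le \tfrac1{10},
\end{equation}
each of which is weaker than every H\"older modulus. For $K>1/\sqrt2$, Theorem \ref{main} states that \eqref{ps} has a global weak solution with local modulus $\omega_K$ {\bf if and only if} there is no initial compression. The data need only be continuous, no entropy condition is imposed, and the condition on $p'''$ is removed. For $K<1/\sqrt2$ the criterion is false: by Theorem \ref{sharp}, all bounded $C^1$ data of small oscillation, compressive or not, have a global weak solution with modulus $\omega_K$.

The mechanism behind the threshold is as follows. A wave of amplitude $a$ can be kept from breaking only by waves of the other family, with total variance about $a^2$ and with frequencies at least $1/a$ times higher. This variance can be shared among about $\log(1/a)$ octaves. Hence each factor $1/a$ in frequency reduces the amplitude by at most a factor $\sqrt{\log(1/a)}$. Iterating this relation gives \eqref{mod} with $K=1/\sqrt2$.

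For the full system, the entropy inequality removes the need for any modulus. Theorem \ref{full} states that a continuous entropy solution of \eqref{euler} with $C^1$ data is locally Lipschitz. Consequently, both the isentropic criterion and the strong compression theorem of \cite{CPZ} become statements about the loss of continuity itself. The main difficulty is that entropy production could make $S$ rough, and a rough entropy couples the two acoustic families.

Both regularity results rest on a version of Lax's Riccati equation for averages of a continuous solution. It develops the idea in \cite{Daf06} of integrating the equation on the two sides of a characteristic. The counterexamples use a Nash iteration in the spirit of \cite{DLS,CVY}. Concentrating the error before correcting it, and using disjointly supported building blocks, are ideas borrowed from \cite{Isett,DS}.

\section{Loss of continuity for the p-system}

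Subsection \ref{s21} contains the Riccati inequality. The criterion is proved in Subsection \ref{s22}, and its sharpness in Subsection \ref{s23}.

\subsection{Lax's Riccati equation for continuous solutions}\label{s21}

Consider a strictly hyperbolic flux $F$ with an entropy pair $(\eta,q)$, all of class $C^3$, with $D^2\eta>0$. There are two unknowns in this section and three in Section \ref{s3}; in the first case all terms with index $3$ are absent. The fields $1$ and $2$ are genuinely nonlinear, and $\{i,j\}=\{1,2\}$. For \eqref{ps} we use $\eta=\frac12u^2-\int p\,d\tau$ and $q=up$.

Let $U$ be a continuous solution near the origin. We rescale $t$, make an affine change of unknowns, and subtract the affine part of $\eta$. Then $U(0,0)=0$ and
\begin{equation}\label{norm}
\begin{gathered}
F_k=\lambda_kU_k+O(|U|^2),\qquad |\lambda_k|\le\tfrac12,\qquad \partial_i^2F_i(0)=1,\\
\eta=\tfrac12\sum\beta_kU_k^2+O(|U|^3),\qquad q=\tfrac12\sum\lambda_k\beta_kU_k^2+O(|U|^3),
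\end{gathered}
\end{equation}
with $\beta_k>0$. The Hessian of $\eta$ is diagonal at $0$ because $D^2\eta\,DF$ is symmetric.

Two exact transformations simplify the quadratic terms. The first is of Euler--Lagrange type, cf.\ Wagner \cite{Wagner}. Let
\[
g=1+a\cdot U+a_0\eta,\qquad f=a\cdot F+a_0q,
\]
with constants such that $g_t+f_x=0$. For the p-system we take $a_0=0$. Then $dy=g\,dx-f\,dt$ defines a $C^1$ change of coordinates. A balance law $A_t+B_x=\mathfrak m$, with $A,B$ continuous and $\mathfrak m$ a measure, becomes
\[
\hat A_t+\hat B_y=\hat{\mathfrak m},\qquad \hat A=A/g,\qquad \hat B=B-f\hat A,
\]
where $\hat{\mathfrak m}$ is the image measure. We have $Df=Dg\,DF$ and $D_{\hat U}\hat\eta\,(I-\hat U\,Dg)=D\eta-\hat\eta\,Dg$. Hence $(\hat\eta,\hat q)$ is an entropy pair for $\hat F$ in the unknown $\hat U$. The expansions \eqref{norm} persist, and the quadratic part of the $i$-th flux gains the term
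\begin{equation}\label{gain}
\hat U_i\sum_k(\lambda_i-\lambda_k)a_k\hat U_k .
\end{equation}
We choose $a_1,a_2$ so that $\hat U_1\hat U_2$ disappears from $\hat F_1$ and $\hat F_2$.

Secondly, put $W=\hat U+b\hat\eta$ and $G=\hat F+b\hat q$, with a constant vector $b$ such that $b_3=0$. As a function of $W$, the flux $G_i$ gains $\frac12b_i\sum_k(\lambda_k-\lambda_i)\beta_kW_k^2$. Given $\eps\in(0,1]$, we can therefore arrange that
\begin{equation}\label{nf}
G_i=\lambda_iW_i+\tfrac12W_i^2-\tfrac\eps2W_j^2+W_3L_i(W)+O(|W|^3),
\end{equation}
where $L_i$ is linear. All bounds are uniform in $\eps$ and locally uniform in the base state. Let $\Lambda_i(W)$ be the eigenvalues of $DG$, and $l_i(W)$ the left eigenvectors with $i$-th component $1$.

Let $\varphi(y)=\frac12e^{-|y|}$, and write $\bar v=\varphi*v$ for convolution in $y$. Then $\bar v_{yy}=\bar v-v$. Define
\[
V=W-\bar W,\qquad N_k=\ol{W_k^2}-\bar W_k^2,\qquad N=\sum N_k,\qquad \alpha_i=l_i(\bar W)\cdot\bar W_y .
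\]
Since $|\varphi'|=\varphi$ and $N_k=\min_{w\in\R}\ol{(W_k-w)^2}$,
\begin{equation}\label{harnack}
|\partial_y\bar W_k|^2\le N_k,\qquad N_k(y',t)\le e^{|y-y'|}N_k(y,t).
\end{equation}
An \emph{$i$-curve} is a solution $y=\xi(t)$ of $\dot\xi=\Lambda_i(\bar W)+V_i$. By Peano's theorem, one passes through every point of an open set where $W$ is continuous. For small $W$ we have $|\dot\xi|\le1$. We write $\int_\xi$ for the integral in $t$ along the curve.

\begin{lemma}\label{ric}
Let $|W|\le\delta\le\eps/C_0$, where $C_0$ is a large constant, and let
\[
W_t+(G(W)+e)_y=\mathfrak m,
\]
where $e$ is bounded and $\mathfrak m$ is a measure. Let $\xi$ be an $i$-curve for $|t-t_1|\le2\rho$, near which $W$ and $e$ are continuous. Suppose that a continuous function $Z\ge0$ satisfies
\begin{equation}\label{Zhyp}
V_3^2+N_3\le CZ+C\delta^2(|V|^2+N)
\end{equation}
on $\xi$. Put $\zeta(t)=\min\{1,(2-|t-t_1|/\rho)_+\}$. Then
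\begin{multline}\label{R}
|\alpha_i(\xi(t_1),t_1)|+\int_\xi\zeta^2(V_i^2+N_i)\\
\le C\Big[\frac1\rho+\rho\|e\|_\infty+\int_\xi\zeta^2\Big(\eps N_j+\frac Z\eps\Big)+\int\zeta^2\varphi(y-\xi(t))\,d|\mathfrak m|\Big].
\end{multline}
\end{lemma}

\begin{proof}
Let $\mathfrak m_\xi$ be the projection of $\varphi(y-\xi(t))|\mathfrak m|$ to the $t$-axis, and let $\mathcal G=G(W)+e$. Along $\xi$, as measures in $t$,
\begin{align*}
d\bar W&=(\dot\xi\,\bar W_y-\bar{\mathcal G}_y)\,dt+O(d\mathfrak m_\xi),\\
d\bar W_y&=(\mathcal G-\bar{\mathcal G}-\dot\xi\,V)\,dt+O(d\mathfrak m_\xi).
\end{align*}
To see this, test the equation with mollifications of $\varphi$ and $\varphi'$ centered on $\xi$. The continuity of $W$ and $e$ allows us to pass to the limit. Thus $\bar W$ and $\bar W_y$ are continuous and of bounded variation along $\xi$, and the chain rule applies to $\alpha_i$.

Put $E=|V|^2+N$. Expand $G$ around the value of $\bar W$ on the curve. The linear term $\Lambda_i\,l_i\cdot V$ cancels against part of $\dot\xi\,l_i\cdot V$. So \eqref{nf} and \eqref{Zhyp} give
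\[
l_i\cdot(G-\bar G-\dot\xi V)\le-\tfrac12(V_i^2+N_i)-\tfrac\eps2V_j^2+\tfrac\eps2N_j+C\sqrt{ZE}+C\delta E .
\]
For $k\ne i$, the $k$-th component of $l_i$ is $\partial_kG_i/(\lambda_i-\lambda_k)$ to first order at $0$. The $k$-th component of $\dot\xi\bar W_y-\bar G_y$ is $O(\sqrt{N_k}+\delta\sqrt N)$. By \eqref{nf} and \eqref{harnack},
\[
\big|\big(Dl_i\,(\dot\xi\bar W_y-\bar G_y)\big)\cdot\bar W_y\big|\le C\eps N_j+C\sqrt{ZE}+C\delta E .
\]
Moreover $E\le C(V_1^2+V_2^2+N_1+N_2+Z)$ and $\alpha_i^2\le2N_i+C\delta^2E$. For large $C_0$, Young's inequality yields
\[
d\alpha_i\le\Big[-\frac1{10}(\alpha_i^2+V_i^2+N_i)+C\Big(\eps N_j+\frac Z\eps+\|e\|_\infty\Big)\Big]dt+C\,d\mathfrak m_\xi .
\]
Multiply by $\zeta^2$ and use $2\zeta\zeta'\alpha_i\le\frac1{10}\zeta^2\alpha_i^2+10\zeta'^2$. Integration over $t<t_1$ bounds $\alpha_i(\xi(t_1),t_1)$ from above, and integration over $t>t_1$ bounds it from below. Integration over all $t$ bounds the second term in \eqref{R}.
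\end{proof}

In applications, $W$ is given in a rectangle and is extended by zero in $y$. This adds bounded sources on the two vertical sides. At distance $d$ from these sides, their effect on all averages is $O(e^{-d})$.

\subsection{Singularity formation in the p-system: $K>1/\sqrt2$}\label{s22}

\begin{assumption}\label{ass}
The pressure $p\in C^3(0,\infty)$ satisfies $p'<0<p''$ and $\int_0^1c\,d\tau=\infty$. The data $(\tau_0,u_0)$ are continuous, $\tau_0>0$, and $r_0,s_0$ are bounded.
\end{assumption}

Let $\mathcal C_K$ be the class of continuous $U=(\tau,u):\R\times[0,\infty)\to(0,\infty)\times\R$ which have a constant multiple of $\omega_K$ as a modulus of continuity on each compact subset of $\{t>0\}$. Our first main result is the following.

\begin{theorem}\label{main}
Let $K>1/\sqrt2$ and let Assumption \ref{ass} hold. The Cauchy problem for \eqref{ps} has a weak solution in $\mathcal C_K$ if and only if
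\begin{equation}\label{mono}
s_0\ \text{ and }\ r_0\ \text{ are nondecreasing}.
\end{equation}
In that case the solution is unique in $\mathcal C_K$, and it is locally Lipschitz for $t>0$.
\end{theorem}

\begin{remark}
Assumption \ref{ass} covers the pressures and data of \cite[Theorem 2.3 and Appendix A]{CPZ}. It also allows the isothermal law and a far-field vacuum.
\end{remark}

The key step is a local regularity statement.

\begin{proposition}\label{reg}
Let $p\in C^3$, $p'<0<p''$ and $K>1/\sqrt2$. A weak solution of \eqref{ps} in an open set, with $\tau>0$ and with local modulus of continuity $C\omega_K$, is locally Lipschitz.
\end{proposition}

\begin{proof}
By scaling, we may assume that $U$ has modulus $C\omega_K$ on $[-2,2]^2$. Extend it by zero for $|x|>2$. Put $\varphi_\ell=\ell^{-1}\varphi(\cdot/\ell)$ and $\mathcal Q_\ell U=\ell\,\partial_x\varphi_\ell*U$. For $z=(x,t)\in(-1,1)^2$ let $d(z)=1-|z|_\infty$. For small $\theta$ define
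\[
\Gamma(\theta)=\sup|\mathcal Q_\ell U(z)|,\qquad
\Omega(\theta)^2=\sup\ \min_{w\in\R^2}\frac1{2\ell}\int_{x-\ell}^{x+\ell}|U(x',t)-w|^2dx',
\]
both suprema being over all $z$ and $\ell\le\theta d(z)$. These functions are nondecreasing and $O(\omega_K(\theta))$. Covering an interval by overlapping shorter ones gives $\Omega(2\theta)\le C\Omega(\theta)$.

\smallskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{LP}
\Omega(\theta)^2\le C\int_0^\theta\Gamma(\sigma)^2\,\frac{d\sigma}\sigma+C\theta^2 .
\end{equation}
Let $d=d(z)$, $\ell\le\theta d/4$ and $I=[x-\ell,x+\ell]$. Taking Fourier transforms shows that
\[
\varphi_\ell*U-U=2\int_0^\ell\mathcal Q_\sigma(\mathcal Q_\sigma U)\frac{d\sigma}\sigma,\qquad
\Big\|\int\mathcal Q_\sigma v_\sigma\frac{d\sigma}\sigma\Big\|_{L^2}^2\le C\int\|v_\sigma\|_{L^2}^2\frac{d\sigma}\sigma .
\]
Within distance $d/2$ of $x$ we have $|\mathcal Q_\sigma U|\le\Gamma(2\sigma/d)$. Apply the second inequality to $v_\sigma=\mathbf 1_{3I}\mathcal Q_\sigma U$. The rest of $\mathcal Q_\sigma U$ contributes on $I$ at most
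\[
C\int_0^\ell\big(e^{-\ell/\sigma}\Gamma(2\sigma/d)+e^{-d/(4\sigma)}\big)\frac{d\sigma}\sigma .
\]
Finally, $\varphi_\ell*U$ oscillates on $I$ by at most $2\Gamma(\theta/2)$. By the Cauchy--Schwarz inequality and the monotonicity of $\Gamma$, the right side of \eqref{LP} bounds $\Omega(\theta/4)^2$. The claim follows.

\smallskip\noindent\emph{Step 2.} We claim that, for $\vartheta\le\theta\le\varrho$ and $\varrho$ small,
\begin{equation}\label{key}
\Gamma(\theta)^2\le CB^2,\qquad B^2:=\omega_K(\varrho)\Omega(\theta)^2+\Omega(\vartheta)^2+\frac\theta\vartheta\,\Omega(\vartheta)^3+\frac{\theta^2}{\varrho^2}.
\end{equation}
Fix $z$ and $\ell\le\theta d$, and put $h=\vartheta d$. We may assume that $\theta/\varrho$ is small. We may also assume that $h\le\ell$, since otherwise $|\mathcal Q_\ell U(z)|\le C\Omega(\vartheta)+C\theta$.

Use the normal form \eqref{nf} based at $z$, on a square of size comparable to $\varrho d$, with $\delta=C\omega_K(\varrho)$ and $\eps=C_0\delta$. These changes of variables are bi-Lipschitz, so they preserve mean oscillations up to constants. Let $U^h$ be the mollification of $\hat U$ in $y$ by a smooth kernel supported in $[-h,h]$, and let $R=(\hat F(\hat U))^h-\hat F(U^h)$. As in \cite{CET},
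\[
|R|\le C\Omega(\vartheta)^2,\qquad |U^h_y|\le C\Omega(\vartheta)/h,
\]
and
\begin{gather*}
U^h_t+(\hat F(U^h)+R)_y=0,\\
\hat\eta(U^h)_t+\big(\hat q(U^h)+D\hat\eta(U^h) R\big)_y=(D^2\hat\eta(U^h)\,U^h_y)\cdot R .
\end{gather*}
Rescale $(y,t)$ so that $\ell$ becomes $1$. Then $W=U^h+b\hat\eta(U^h)$ satisfies the hypotheses of Lemma \ref{ric} with $Z=0$ and
\[
|e|\le C\Omega(\vartheta)^2,\qquad |\mathfrak m|\le C\Omega(\vartheta)^3\theta/\vartheta,\qquad N\le C\Omega(\theta)^2 .
\]
In the middle half of the square, the errors from its sides are exponentially small in $\varrho/\theta$, hence $O(B^2)$. Apply \eqref{R} with $\rho$ a small multiple of $1/B$. This is allowed because $1/B\le\varrho/\theta$. We obtain $|\alpha_1|+|\alpha_2|\le CB$, and so $|\bar W_y|\le CB$ at the center.

It remains to return to the original variables. Replacing $U^h$ by $\hat U$ changes $\bar W_y$ by $O(\Omega(\vartheta))$. The map $U\mapsto\hat U+b\hat\eta-U$ has Lipschitz constant $O(\delta)$. Also $\varphi'(y(x))y_x-\varphi'(x)=O(\delta e^{-|x|/2})$, and both kernels have integral zero up to the side errors. Hence replacing $(W,y)$ by $(U,x)$ costs $O(\delta\Omega(\theta))$. This proves \eqref{key}.

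\smallskip\noindent\emph{Step 3.} Put $A(\theta)^2=\theta+\int_0^\theta\Gamma^2\,d\sigma/\sigma$ and fix $K'\in(1/\sqrt2,K)$. For small $\theta$ we have $\Omega\le CA$ and $A\le\omega_{K'}$. We claim that $A(\theta)<\theta^{2/5}$ for all small $\theta$.

Apply \eqref{key} at each $\sigma\in[\vartheta,\theta]$ with $\varrho=\sqrt\sigma$, and integrate against $d\sigma/\sigma$. Since $\int_0^\theta\omega_K(\sqrt\sigma)\,d\sigma/\sigma\to0$, the first term is absorbed, and
\[
A(\theta)^2\le CA(\vartheta)^2\Big(1+\log\frac\theta\vartheta+\frac\theta\vartheta A(\vartheta)\Big)+C\theta .
\]
Suppose that $A(\theta)\ge\theta^{2/5}$ for a small $\theta$, and take $\vartheta=\theta A(\theta)$. Then
\[
A(\theta)^2\le CA(\vartheta)^2\log(1/A(\theta)).
\]
In particular $A(\vartheta)\ge A(\theta)^{7/5}\ge\vartheta^{2/5}$, so the argument can be repeated along $\theta_{k+1}=\theta_kA(\theta_k)$. With $n_k=\log(1/\theta_k)$ and $x_k=\log(1/A(\theta_k))\to\infty$, we get
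\[
n_{k+1}=n_k+x_k,\qquad x_k\le x_{k+1}\le x_k+\tfrac12\log(Cx_k).
\]
Thus $x_{k+1}^2-x_k^2\le(1+o(1))(n_{k+1}-n_k)\log x_k$. Summation gives $x_k^2\le(1+o(1))n_k\log x_k$, and therefore
\[
x_k^2\le\big(\tfrac12+o(1)\big)n_k\log n_k .
\]
But $A\le\omega_{K'}$ means $x_k^2\ge K'^2n_k\log n_k$. This contradiction proves the claim.

\smallskip\noindent\emph{Step 4.} Now $\Omega(\vartheta)^3/\vartheta\to0$. Let $\vartheta\to0$ in \eqref{key}, and fix $\varrho$ small. By \eqref{LP}, the function $Y(\theta)=\int_0^\theta\Gamma^2\,d\sigma/\sigma$ satisfies
\[
\theta Y'=\Gamma^2\le\tfrac12Y+C\theta^2\quad\text{a.e.},\qquad Y=O(\theta^{4/5}).
\]
Integrating $(\theta^{-1/2}Y)'$ from $0$ gives $Y\le C\theta^2$, so $\Gamma\le C\theta$. Hence $|U_x|\le C/d$, and the equations bound $U_t$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Write $\partial_\pm=\partial_t\pm c\,\partial_x$ and $\kappa=-c'/(2c)>0$. A locally Lipschitz solution satisfies, almost everywhere,
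\begin{equation}\label{ids}
\partial_+s=\partial_-r=0,\qquad c_x=\kappa(s_x-r_x),\qquad \partial_+c=-2\kappa c\,r_x .
\end{equation}
The map $\tau\mapsto s-r$ is a decreasing bijection onto an interval $(w_*,\infty)$ with $w_*\ge-\infty$. Choose $\bar c$ such that $c\le\bar c-1$ whenever $s-r\le\sup s_0-\inf r_0+1$.

By Proposition \ref{reg}, a solution in $\mathcal C_K$ is locally Lipschitz for $t>0$. Consider any triangle $|x-x_1|\le\bar c(t_1-t)$, $t\ge0$. As long as $c\le\bar c$ in it, both characteristics run back to $t=0$ inside it, and this gives $c\le\bar c-1$. By continuity, $c<\bar c$ everywhere, and $r,s$ keep their initial bounds.

\smallskip\noindent\underline{\bf 1) Sufficiency}.
Mollify $r_0$ and $s_0$ at scale $1/n$, and add $1/n$ to $s_0$. The new data are smooth, satisfy \eqref{mono}, and take values in a compact set of states. They have local $C^1$ solutions \cite{LiYu}, for which
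\[
\partial_+s_x=\kappa s_x(r_x-s_x),\qquad \partial_-r_x=\kappa r_x(s_x-r_x).
\]
Hence bounds $0\le r_x,s_x\le M$ propagate in every triangle as above. This invariant region is the one used in \cite{Chen}. It gives $0\le\tau_t=u_x\le M$, so the approximate solutions are global.

On a bounded $x$-interval, the approximations stay in a fixed compact set of states for a short time independent of $n$. They are also equicontinuous at $t=0$. Both facts hold because $r,s$ are transported with speed at most $\bar c$. During this time, Lax's equation
\[
\partial_+(\sqrt c\,s_x)=-\kappa c^{-1/2}(\sqrt c\,s_x)^2
\]
and its analogue for $r_x$ give $r_x,s_x\le C/t$. The invariant region then bounds $r_x$, $s_x$ and $\tau$ on compact subsets of $\{t>0\}$, uniformly in $n$. A subsequence converges locally uniformly to a solution, which is locally Lipschitz for $t>0$.

\smallskip\noindent\underline{\bf 2) Necessity}.
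Fix $t_0>0$, and let $X(a,t)$ be the forward characteristic through $(a,t_0)$. This flow is locally bi-Lipschitz. So for almost every $a$, the derivative $s_x(a,t_0)$ exists, and the solution is differentiable at $(X(a,t),t)$ for almost every $t$. For such $a$ we have $X_a=\exp\int c_x\,dt$ and $s_xX_a=s_x(a,t_0)$. By \eqref{ids},
\begin{equation}\label{jac}
0<c^{-1/2}X_a=c^{-1/2}(a,t_0)+s_x(a,t_0)\int_{t_0}^t\kappa c^{-1/2}\,dt'
\end{equation}
along the characteristic.

Suppose that $s_x(a,t_0)<0$. The backward characteristic through $(X(a,t),t)$ meets $t=t_0$ at a point $\beta(t)>a$, and $\beta$ is increasing. Choose $a'\in(a,\beta(t_0+1))$ with $\Delta:=s(a,t_0)-s(a',t_0)>0$. For $t\ge t_0+1$, this backward characteristic has crossed $X(a',\cdot)$, at a point where $s-r>w_*$. Hence $s-r>w_*+\Delta$ at $(X(a,t),t)$. As $r,s$ are bounded, $\tau$ stays in a compact subset of $(0,\infty)$ along $X(a,\cdot)$. The integral in \eqref{jac} then diverges, a contradiction.

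Thus $s(\cdot,t_0)$ is nondecreasing, and by symmetry so is $r(\cdot,t_0)$. Letting $t_0\to0$ gives \eqref{mono}.

\smallskip\noindent\underline{\bf 3) Uniqueness}.
For two solutions put $\mathcal H=\frac12(u-\tilde u)^2+\int_{\tilde\tau}^\tau(\tilde p-p(v))\,dv$, as in \cite{DiPerna}. By part 2) we have $\tilde u_x\ge0$, so
\[
\mathcal H_t+\big((u-\tilde u)(p-\tilde p)\big)_x=-\tilde u_x\big(p-\tilde p-p'(\tilde\tau)(\tau-\tilde\tau)\big)\le0 .
\]
The flux is at most $\bar c\,\mathcal H$ in absolute value. Integration over triangles gives $\mathcal H=0$.
\end{proof}

\subsection{Global solutions with compression: $K<1/\sqrt2$}\label{s23}

\begin{theorem}\label{sharp}
Let $p\in C^3$ with $p'<0<p''$, and let $U_*=(\tau_*,u_*)$ with $\tau_*>0$. There is $\eps_0>0$ with the following property. For all $U_0\in C^1(\R)$ with bounded derivative and $\|U_0-U_*\|_\infty\le\eps_0$, the Cauchy problem for \eqref{ps} has a global weak solution which belongs to $\mathcal C_K$ for every $K<1/\sqrt2$.
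\end{theorem}

The notation of this subsection is independent of the previous ones. Fix a smooth even $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

The building block is a nearly square wave of one family. Its transition layers are held open by a lacunary wave of the other family.

\begin{lemma}\label{profile}
There is $C_*>1$ with the following property. For each integer $J\ge1$ there are smooth functions $F(T)$ and $\Xi(A,X,T)$, $0\le A\le1$, which are periodic in $X,T$ and have $C^3$ norms at most $C_*^J$, such that $\Xi(0,\cdot,\cdot)=0$ and
\begin{equation}\label{cell}
|F''|+|\Xi_{XX}|\le C\sqrt J,\qquad \big|\Xi_{XT}+(AF''+\Xi_{XX})^2-A^2\big|\le C/J .
\end{equation}
\end{lemma}

\begin{proof}
Put $\beta=\sqrt{2/J}$ and $T_j=4^{-j}/(16\beta)$. For $0\le j\le J$ solve
\[
\partial_Tg_j+\partial_X(g_j^2)=0,\qquad g_j|_{T=0}=A\beta\sum_{k=1}^j\cos4^kX .
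\]
For $|T|\le2T_j$ the characteristic map has Jacobian at least $2/3$. So $g_j$ is smooth there, $|g_j|\le\sqrt{2J}$ and $|\partial_Xg_j|\le2\beta4^j$. By implicit differentiation, its derivatives in $(A,X,T)$ of any fixed order are at most $C^J$.

Let $\Phi_j$ be the primitive of $g_j$ in $X$ with mean zero. The mean of $g_j^2$ is conserved, so
\[
\partial_T\Phi_j+g_j^2=A^2j/J .
\]
Subtract the equations for $j$ and $j-1$, and integrate along characteristics. For $|T|\le2T_j$ this gives
\[
|g_j-g_{j-1}|\le C\beta,\qquad |\Phi_j-\Phi_{j-1}|\le\beta4^{-j}+2T_j/J\le CT_j/J .
\]
Set
\[
\chi_j=\chi(T/T_j),\qquad \Phi=\sum_{j=1}^J\chi_j(\Phi_j-\Phi_{j-1}),\qquad \rho=\frac1J\sum_{j=1}^J\chi_j .
\]
Near any given $T$ we have $\Phi=\chi_j\Phi_j+(1-\chi_j)\Phi_{j-1}$ for one $j$. Therefore
\[
\Phi_T+\Phi_X^2-A^2\rho=\chi_j'(\Phi_j-\Phi_{j-1})-\chi_j(1-\chi_j)(g_j-g_{j-1})^2=O(1/J).
\]

Both $\Phi$ and $\rho$ vanish for $|T|\ge T_0/2$. Extend them from $[-T_0,T_0]$ with period $2T_0$. On that interval let
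\[
f=\operatorname{sgn}(T)(1-\chi_J)\sqrt{1-\rho+1/J},
\]
and extend it by $f(T+2T_0)=-f(T)$. Then $f$ is smooth, has mean zero, and $f^2=1-\rho+O(1/J)$. Take $F$ periodic with $F''=f$, and put
\[
\Xi(A,X,T)=(\partial_X^{-1}\Phi)\big(A,X-2AF'(T),T\big),
\]
using the primitive with mean zero. Then $\Xi_{XT}+(Af+\Xi_{XX})^2=\Phi_T+\Phi_X^2+A^2f^2$, which gives \eqref{cell}.
\end{proof}

We say that a $C^1$ triple $(\tau,u,R)$ on $\R\times[0,\infty)$ has \emph{type $(a,\lambda,\pm)$} if
\begin{equation}\label{sub}
\tau_t=u_x,\qquad u_t+(p(\tau)+R)_x=0,
\end{equation}
and, with $U=(\tau,u)$ and $\partial_\pm=\partial_t\pm c(\tau)\partial_x$,
\begin{equation}\label{type}
|R|\le a^2,\qquad a|\nabla U|+|\nabla R|\le a^2\lambda,\qquad a|\partial_\pm\tau|+|\partial_\pm R|\le a^3\lambda .
\end{equation}
The last condition says that the triple varies slowly along one family. It will let each step cost essentially one factor $1/a$ in frequency, as the sharp constant requires. For small $a$ put
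\[
m=\exp\Big(\frac{\log(1/a)}{\log\log(1/a)}\Big),\qquad J=\Big\lfloor\frac{\log m}{\log C_*}\Big\rfloor .
\]
As $a\to0$, every power of $J$ is $o(m)$, and every power of $m$ is $o(1/a)$.

\begin{lemma}\label{step}
There are $a_*,C_1>0$, depending only on $p$ and $\tau_*$, with the following property. Let $(\tau,u,R)$ have type $(a,\lambda,\pm)$, with $a\le a_*$ and $|\tau-\tau_*|\le\tau_*/2$. Let $R=0$ for $t\le t_0$, where $t_0>2/(a\lambda)$. Then there is a triple $(\tau',u',R')$ of type
\[
\big(C_1a/\sqrt J,\ m^{10}\lambda/a,\ \mp\big)
\]
which agrees with $(\tau,u,R)$ for $t\le t_0-2/(a\lambda)$ and satisfies $|U'-U|\le C_1a\sqrt J$.
\end{lemma}

\begin{proof}
By reflection we may take the sign $+$. Add to $R$ a smooth function of $t$ which increases from $0$ to $a^2$ on $[t_0-1/(a\lambda),t_0]$. This preserves \eqref{sub}, and preserves \eqref{type} up to a constant factor. Now $0\le R\le2a^2$. We shall define
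\begin{equation}\label{new}
\tau'=\tau+\psi_{xx},\qquad u'=u+\psi_{xt},\qquad R'=R-\psi_{tt}-p(\tau')+p(\tau),
\end{equation}
which satisfies \eqref{sub} for any smooth $\psi$. Set
\[
w=\frac1{\lambda m},\qquad\sigma=am,\qquad \nu_1=\lambda m^2,\qquad\nu_2=\lambda m^3,\qquad\nu_3=\lambda m^6 .
\]

\smallskip\noindent\emph{Step 1: freezing the coefficients.}
Let $z_i=(x_i,t_i)$ run through the points of $w\Z\times(w/\sigma)\Z$ with $t_i\ge0$, and let $c_i,R_i$ be the values of $c,R$ there. Put
\[
\tilde\chi_i=\chi\Big(\frac{x-x_i-c_i(t-t_i)}w\Big)\chi\Big(\frac{\sigma(t-t_i)}w\Big).
\]
Follow the forward characteristic from $z_i$, and then move horizontally. By \eqref{type},
\begin{equation}\label{frozen}
a|\tau-\tau(z_i)|+|R-R_i|\le Ca^2/m\qquad\text{on }\operatorname{supp}\tilde\chi_i .
\end{equation}
Thus overlapping boxes have slopes within $Ca/m\ll\sigma$ of each other, and the overlap is bounded. Following the characteristic from any point to the nearest lattice time shows that some $\tilde\chi_i$ equals $1$ at that point. Let $\chi_i=\tilde\chi_i/\sum_k\tilde\chi_k$, and
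\[
\nabla_i=\big(\partial_x,\ \sigma^{-1}(\partial_t+c_i\partial_x)\big),\qquad \Box_i=\partial_t^2-c_i^2\partial_x^2 .
\]
Then $|\nabla_i^k\chi_i|\le C_kw^{-k}$ and $R=\sum R_i\chi_i+O(a^2/m)$. Note that $\Box_i$ is $\sigma$ times a quadratic form in $\nabla_i$ with bounded coefficients.

\smallskip\noindent\emph{Step 2: moving the error into disjoint cells.}
Choose a smooth $1$-periodic $\theta\ge0$, supported in $(0,\frac12)+\Z$, with $\int_0^1\theta^2=1$. Let $\Theta$ be periodic with $\Theta''=1-\theta^2$. For $j\in\Z$ let $\phi_j=\nu(x-j\sigma t)$, where $\nu=\nu_1$ for odd $j$ and $\nu=\nu_2$ for even $j$. Define
\[
P_j=\theta^2(\phi_j)\,\theta^2(\phi_{j+1}+\tfrac12).
\]
The supports of $P_j$ and $P_{j+1}$ are disjoint.

Assign to the box $i$ the index $j(i)=\lfloor c_i/\sigma\rfloor+2$. Denote the two arguments of $\theta$ in $P_{j(i)}$ by $\phi',\phi''$, ordered so that their frequencies are $\nu_1,\nu_2$. Their speeds $v',v''$ lie in $[c_i+\sigma,c_i+3\sigma]$. Put
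\[
\psi_i=R_i\chi_i\Big[\frac{\Theta(\phi')}{\nu_1^2(v'^2-c_i^2)}+\frac{\theta^2(\phi')\,\Theta(\phi'')}{\nu_2^2(v''^2-c_i^2)}\Big].
\]
In $\Box_i\psi_i$, each derivative which does not fall on $\Theta$ gains a factor $1/m$. Hence
\begin{equation}\label{psii}
\begin{gathered}
\Box_i\psi_i=R_i\chi_i(1-P_{j(i)})+O(a^2/m),\qquad |\nabla^2\psi_i|\le Ca/m,\\
a|\nabla^3\psi_i|+|\nabla\Box_i\psi_i|\le Ca^2\nu_2 .
\end{gathered}
\end{equation}

A \emph{cell} of index $j$ is a parallelogram $Q$ on which each of $\phi_j$ and $\phi_{j+1}+\frac12$ ranges over one component of $(0,\frac12)+\Z$. On it, $x-j\sigma t$ and $\sigma t$ vary by $O(w/m)$. So $\sum_{j(i)=j}R_i\chi_i$ differs on $Q$ by $O(a^2/m)$ from its infimum $R_Q\ge0$. Keep only the cells with $R_Q>0$, and write $P_Q=P_j\mathbf 1_Q$. Overlapping boxes have indices differing by at most one. Therefore the functions $P_Q$ of the retained cells have disjoint supports, and
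\begin{equation}\label{moved}
R-\sum_i\Box_i\psi_i=\sum_QR_QP_Q+O(a^2/m).
\end{equation}

\smallskip\noindent\emph{Step 3: cancelling the error in a cell.}
Let $c_Q$ and $b_Q$ be the values of $c$ and $p''/2$ at a point of $Q$. Since $Q$ lies in a fixed dilate of a box, the argument for \eqref{frozen} shows that $\tau$ oscillates on $Q$ by $O(a/m)$. With $C_2=\sqrt2\max\theta^2$, set
\begin{gather*}
A=\frac{\sqrt{R_QP_Q}}{C_2a}\in[0,1],\qquad a_Q=\frac{C_2a}{\sqrt{b_Q}},\qquad \nu_4=-\frac{4c_Q^2\nu_3}{b_Qa_Q},\\
T=\nu_3(x-c_Qt),\qquad X=\nu_4(x+c_Qt),\\
\psi_Q=a_Q\big[\nu_3^{-2}AF(T)+\nu_4^{-2}\Xi(A,X,T)\big].
\end{gather*}
The function $\psi_Q$ is smooth and supported in $Q$. Define $\nabla_Q$ and $\Box_Q$ as in Step 1, with the speed $c_Q$. Then $|\nabla_Q^kA|\le C_k\nu_2^k$, and the $C^3$ norms of the profiles are at most $m$.

On functions of $(X,T)$ we have $\Box_Q=-4c_Q^2\nu_3\nu_4\partial_X\partial_T$. In $\Box_Q\psi_Q$, derivatives of $A$ contribute at most
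\[
Cam\big(\sigma\nu_2/\nu_3+\nu_2/|\nu_4|\big)\le Ca^2/m .
\]
Thus
\[
\Box_Q\psi_Q=b_Qa_Q^2\,\Xi_{XT}+O(a^2/m),\qquad \partial_x^2\psi_Q=a_Q(AF''+\Xi_{XX})+O(a/m).
\]
By \eqref{cell},
\begin{equation}\label{psiQ}
\Box_Q\psi_Q+b_Q(\partial_x^2\psi_Q)^2=R_QP_Q+O(a^2/J),\qquad |\nabla^2\psi_Q|\le Ca\sqrt J .
\end{equation}

\smallskip\noindent\emph{Step 4: the new triple.}
Let $\psi=\sum_\iota\psi_\iota$, where $\iota$ runs over the boxes and the retained cells. Then $|U'-U|\le Ca\sqrt J$, and $\psi=0$ for $t\le t_0-2/(a\lambda)$. By \eqref{new},
\begin{equation}\label{Rnew}
R'=R-\sum_\iota\Box_\iota\psi_\iota-\sum_\iota(c_\iota^2-c^2)\partial_x^2\psi_\iota-\big[p(\tau')-p(\tau)-p'(\tau)\psi_{xx}\big].
\end{equation}
The third term is $O(a^2\sqrt J/m)$. The bracket equals $\sum_Qb_Q(\partial_x^2\psi_Q)^2$ up to the same error. So \eqref{moved} and \eqref{psiQ} give $|R'|\le Ca^2/J$.

It remains to bound derivatives. The gradients of $a\nabla^2\psi_Q$ and $\Box_Q\psi_Q$ are $O(a^2m|\nu_4|)=O(a\lambda m^7)$. The field $\partial_t-c_Q\partial_x$ annihilates $X$, so their derivatives along it are $O(a^2m\nu_3)=O(a^2\lambda m^7)$. Since $|c(\tau')-c_Q|\le am$ on $Q$, their derivatives along $\partial_-'=\partial_t-c(\tau')\partial_x$ are $O(a^2\lambda m^8)$.

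Any derivative $\partial$ of the last two terms in \eqref{Rnew} is at most
\[
Ca\sqrt J\Big(|\partial\tau|+\sum_\iota|\partial\,\partial_x^2\psi_\iota|\Big).
\]
Together with \eqref{type} and \eqref{psii}, this gives
\[
a|\nabla U'|+|\nabla R'|\le Ca\lambda m^9,\qquad a|\partial_-'\tau'|+|\partial_-'R'|\le Ca^2\lambda m^9 .
\]
As $J^{3/2}=o(m)$, the new triple has the asserted type.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
Let $U^c$ be the classical solution on a short interval $[0,2t_0]$. It satisfies $|U^c-U_*|\le C\eps_0$. Let $U^l$ be the global solution with the same data for the linear pressure $p_l(\tau)=p(\tau_*)+p'(\tau_*)(\tau-\tau_*)$. The function
\[
\psi=\int_0^t(t-t')\big(p_l(\tau^l)-p(\tau^c)\big)\,dt'
\]
satisfies $(\psi_{xx},\psi_{xt})=U^c-U^l$, $|\nabla\psi|\le C\eps_0t$ and $|\psi|\le C\eps_0t^2$. With $\Psi=\chi(t/t_0)\psi$, put
\[
\tau=\tau^l+\Psi_{xx},\qquad u=u^l+\Psi_{xt},\qquad R=p_l(\tau^l)-\Psi_{tt}-p(\tau).
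\]
This triple solves \eqref{sub}, has bounded gradient, and equals $(U^c,0)$ for $t\le t_0$. Also $|R|+|\tau-\tau_*|\le C\eps_0$. It therefore has type $(a_0,\lambda_0,+)$, with $a_0=\sqrt{C\eps_0}$ and any large $\lambda_0$.

Iterate Lemma \ref{step}, obtaining triples $(U_k,R_k)$ with parameters $a_k,\lambda_k$. Put $x_k=\log(1/a_k)$ and $n_k=\log\lambda_k$. For small $\eps_0$, the numbers $a_k\sqrt{x_k}$ and $1/(a_k\lambda_k)$ at least halve at each step. Hence $|\tau_k-\tau_*|\le\tau_*/2$. For large $\lambda_0$, nothing is changed for $t\le t_0/2$. So $U_k$ converges uniformly to a weak solution $U$ with data $U_0$.

The parameters satisfy
\[
x_{k+1}=x_k+\big(\tfrac12+o(1)\big)\log x_k,\qquad n_{k+1}=n_k+(1+o(1))x_k .
\]
Thus $x_k\sim\frac12k\log k$ and $n_k\sim\frac14k^2\log k$, and so $x_k^2\sim\frac12n_{k+1}\log n_{k+1}$. If $\lambda_{k+1}^{-1}<h=|z-z'|\le\lambda_k^{-1}$, then
\[
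|U(z)-U(z')|\le a_k\lambda_kh+2\|U-U_k\|_\infty\le C\sqrt{x_k}\,e^{-x_k}.
\]
For every $K<1/\sqrt2$ this is $O(\omega_K(h))$.
\end{proof}

\section{Full compressible Euler equations}\label{s3}

We now consider \eqref{euler}--\eqref{poly}. A solution is called continuous if $(\tau,u,S)$ is continuous with values in $(0,\infty)\times\R^2$.

\begin{theorem}\label{full}
Let $\gamma>1$, and let $(\tau_0,u_0,S_0)\in C^1(\R)$ with $\tau_0>0$.
\begin{enumerate}
\item Every continuous entropy solution on $\R\times[0,T)$ with these data is locally Lipschitz and has $S=S_0(x)$. If its sound speed is bounded, it is a $C^1$ solution.
\item Suppose that a $C^1$ solution on $\R\times[0,T)$ has unbounded gradient in every neighborhood of $(x_*,T)$. Then no entropy solution which continues it past $T$ is continuous in a neighborhood of $(x_*,T)$.
\item Suppose that $S_0$ is constant and $r_0,s_0$ are bounded. Then a global continuous entropy solution exists if and only if \eqref{mono} holds.
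\end{enumerate}
\end{theorem}

\begin{remark}
By (1), any condition which excludes global $C^1$ solutions also excludes global continuous entropy solutions with bounded sound speed. This applies to the strong compression condition of \cite[Theorem 3.9]{CPZ}.
\end{remark}

The theorem follows from a local statement.

\begin{proposition}\label{loc}
Let $(\tau,u,S)$ be a continuous entropy solution near $(x_0,t_0)$. Let $\theta$ be a Lipschitz function with $\theta(x_0)=t_0$. If $S^0(x):=S(x,\theta(x))$ is Lipschitz near $x_0$, then the solution is Lipschitz near $(x_0,t_0)$.
\end{proposition}

\subsection{Energy estimate}

Take $(x_0,t_0)=(0,0)$, and measure $S$ from its value there. In the unknowns $U=(\tau,u,S)$, the flux $F=(-u,p,0)$ has the entropy pair $(\frac12u^2+\mathcal E,\,up)$, whose Hessian is positive definite. Normalize as in \eqref{norm}, with $U_3=S$ and $\lambda_3=0$. Then
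\begin{equation}\label{src}
U_t+F_x=\nu\mu,\qquad \eta_t+q_x=-\mu,
\end{equation}
where $\nu$ is a constant vector and the measure $\mu\ge0$ is a positive multiple of $S_t$.

We apply Subsection \ref{s21} with $a_0=a\cdot\nu$, so that $g_t+f_x=0$. The coefficient of $U_iU_3$ in $F_i$ is the $U_3$-derivative of the $i$-th eigenvalue. The two acoustic eigenvalues are opposite at every state. So, by \eqref{gain}, one choice of $a_3$ removes this term for both values of $i$. Hence
\begin{equation}\label{speed}
\Lambda_i=\lambda_i+W_i+O(|W|^2).
\end{equation}

From now on we drop the hats. Then \eqref{src} holds in the variables $(y,t)$, and
\[
F_3=-fU_3,\qquad S=gW_3=W_3+O(|W|^2),\qquad W_t+G(W)_y=(\nu-b)\mu .
\]

We choose a large $A$, then $L\gg A$, and set $\eps=L^{-3}$. Next we choose $\delta$ small, depending on $L$. Constants $C$ are independent of these parameters, while $C_A$ and $C_L$ may depend on $A$ and on $(A,L)$ respectively. Restrict the solution to a square around the origin where $|W|,|S|\le\delta$. Choose $d_0>0$ such that $d_0\operatorname{Lip}(S^0)\le\delta$ and the set $|x|+|t-\theta(x)|\le d_0$ lies well inside this square.

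Finally, rescale all coordinates so that a small length $\ell$ becomes $1$. The errors from the sides of the square are exponentially small in $1/\ell$. They are only compared with quantities bounded below by a multiple of $\ell^2$, so we do not display them. Put
\begin{gather*}
Z(y,t)=\int\varphi(y-y')|S(y',t)-S(y,t)|^2dy',\qquad N^*=N+\delta^{-1/2}Z,\\
P=|\partial_y\bar W_1|+|\partial_y\bar W_2|+\delta^{1/4}|\partial_y\bar W_3|+N .
\end{gather*}
As a function of $W$, the difference $S-W_3$ has Lipschitz constant $O(\delta)$. This gives \eqref{Zhyp}, and also $N_3\le CZ+C\delta^2N$. For any $C^2$ function $\Phi$, Taylor's formula gives
\begin{equation}\label{chain}
\partial_y\ol{\Phi(W)}=D\Phi(\bar W)\bar W_y+O(N).
\end{equation}
Let $Q_\rho(z)$ be the square in $(y,t)$ with center $z$ and half side $\rho$.

\begin{lemma}\label{en}
Let $T$ be large, $\rho\ge T/2$, and $P\le2/T$ on $Q_{2\rho}=Q_{2\rho}(z)$. Put $\mathcal N=T^{-1}\iint_{Q_{2\rho}}N^*$. Then
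\[
\mu(Q_\rho)+\sup_{Q_\rho}N\le C\mathcal N .
\]
If $0\le\zeta(t)\le1$, $|\zeta'|\le1/T$, and an $i$-curve $\xi$ lies in $Q_\rho$ for $t\in\operatorname{supp}\zeta$, then
\[
\int_\xi\zeta^2N_j\le C\mathcal N+C\int_\xi\zeta^2(N_i+Z).
\]
\end{lemma}

\begin{proof}
Put $R=\bar F-F(\bar U)$, $H=\bar\eta-\eta(\bar U)$ and $\mathcal J=\bar q-q(\bar U)-D\eta(\bar U)R$. By \eqref{src},
\begin{equation}\label{H}
H_t+\mathcal J_y=-\big(1+D\eta(\bar U)\nu\big)\bar\mu-\big(D^2\eta(\bar U)\bar U_y\big)\cdot R .
\end{equation}
By \eqref{norm},
\[
H=\tfrac12\sum\beta_kN_k+O(\delta N),\qquad \mathcal J=\tfrac12\sum\lambda_k\beta_kN_k+O(\delta N),\qquad |R|\le CN .
\]
Since $F_3=-fU_3$, we have the better bound $|R_3|\le C\sqrt{ZN}+C\delta N$. By \eqref{chain}, $|\partial_y\bar U_i|\le CP$ for $i=1,2$, and $|\partial_y\bar U_3|\le C\delta^{-1/4}P$. The matrix $D^2\eta$ is diagonal up to $O(\delta)$. So the last term in \eqref{H} is $O(PN^*)$.

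Take a cutoff $\chi$ supported in $Q_{2\rho}$, equal to $1$ on $Q_{3\rho/2}$, with $|\nabla\chi|\le C/T$. Testing \eqref{H} with $\chi$ gives $\int\chi\,d\bar\mu\le C\mathcal N$, which bounds $\mu(Q_\rho)$. It follows that the continuous, compactly supported fields $\chi(H,\mathcal J)$ and $\zeta^2\chi(H,\mathcal J)$ have divergences of total mass at most $C\mathcal N$. Their fluxes across any $C^1$ graph obey the same bound.

For horizontal lines this gives $\int\chi N\,dy\le C\mathcal N$, and \eqref{harnack} then bounds $N$ pointwise. On $\xi$ we use $\pm(\mathcal J-\dot\xi H)\ge N_j/C-C(N_i+Z)$, with the sign of $\lambda_j-\lambda_i$.
\end{proof}

\subsection{Loss of continuity for general entropy}

\begin{proof}[\bf Proof of Proposition \ref{loc}]
Let $M=C_1L$ with $C_1$ large, and write $\tilde t=t-\theta(x)$. For $0<D\le d_0/\ell$ put
\[
T(z)=\frac{(D-|x|-|\tilde t|)_+}M,\qquad \mathcal M(D)=\max_z\Big\{T(z)P(z)+\iint_{Q_{T(z)}(z)}N^*\Big\}.
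\]
We show that $\mathcal M(d_0/\ell)<1$ for all small $\ell$. In the original units, this bounds $\partial_y(\varphi_\ell*W)$ near the origin, independently of $\ell$. The solution is then Lipschitz in $x$, and by \eqref{euler} also in $t$.

The function $\mathcal M$ is continuous and tends to $0$ as $D\to0$. If the assertion fails, we can fix $D$ with $\mathcal M(D)=1$, and a point $z$ attaining the maximum. Write $T=T(z)$ and $Q_\rho=Q_\rho(z)$. By continuity of the solution, $P$ and $N^*$ tend to zero uniformly as $\ell\to0$. Hence $T\to\infty$.

For large $C_1$ we have $T/2\le T(\cdot)\le2T$ on $Q_{16LT}$. Using also Lemma \ref{en},
\begin{equation}\label{boot}
P\le\frac2T\ \text{ on }Q_{16LT},\qquad \iint_{Q_{16LT}}N^*\le CL^2,\qquad \mu(Q_{8LT})\le\frac{CL^2}T .
\end{equation}
In the same way, at every point $z'$ with $T'=T(z')\ge T/2$,
\begin{equation}\label{mubox}
\mu(Q_{T'/2}(z'))\le C/T' .
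\end{equation}

\smallskip\noindent\emph{Step 1: the entropy remains nearly Lipschitz.}
Let $I$ be the range of $x$ on $Q_{16LT}$. Let $I'$ be the smallest interval containing $0$ and the range of $\tilde t$ on $Q_{16LT}$. On the column $\Pi=\{x\in I,\ \tilde t\in I'\}$, for large $C_1$,
\[
T(z')\ge\frac T2+\frac{|\tilde t(z')-\tilde t(z)|}M .
\]
For $k\ge0$, the part of $\Pi$ where the right side lies in $[2^{k-1}T,2^kT]$ is covered by $C_L$ squares as in \eqref{mubox}. Summing over $k$ gives $\mu(\Pi)\le C_L/T$.

Put $\sigma=S-S^0(x)$. Since $S$ is nondecreasing in $t$,
\[
\int_I\ \sup_{\tilde t\in I'}|\sigma|\,dx\le C\mu(\Pi)\le C_L/T .
\]
On an $i$-curve, and on its translates in $y$, we have $dx/dt=\lambda_i+O(\delta)$ with $\lambda_i\neq0$. So inside $Q_{16LT}$, the integral of $|\sigma|$ along any such curve, or along any horizontal segment, is at most $C_L/T$.

In the rescaled units $\operatorname{Lip}(S^0)\le\delta/T$. Also $|\sigma|\le2\delta$. Let $\ol{|\sigma|}$ denote the average of $|\sigma|\mathbf 1_{Q_{16LT}}$. Then on $Q_{8LT}$,
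\[
Z\le C\delta^2T^{-2}+C\delta\big(|\sigma|+\ol{|\sigma|}\big),\qquad |\bar S_y|\le C\delta/T+\ol{|\sigma|}.
\]
Use \eqref{chain} for $\Phi=S$, together with \eqref{boot}. For every $i$-curve $\xi$ in $Q_{8LT}$ we conclude that
\begin{equation}\label{Zsmall}
\int_\xi Z\le\frac{C_L\delta}T,\qquad \iint_{Q_{8LT}}Z\le C_L\delta,\qquad |\partial_y\bar W_3(z)|\le\frac{C_L}T .
\end{equation}

\smallskip\noindent\emph{Step 2: the estimate along a curve.}
Let $T\le\rho\le2LT$, and let $\xi$ be an $i$-curve through $z_1=(y_1,t_1)\in Q_\rho$. Combine Lemma \ref{ric} with Lemma \ref{en} on $Q_{4\rho}$. The term $C\eps\int_\xi\zeta^2N_i$ is absorbed. For small $\delta$, \eqref{Zsmall} gives $\eps^{-1}\int_\xi Z\le1/\rho$. By \eqref{src}, $\mu$ has bounded mass on unit squares, so its part outside $Q_{4\rho}$ contributes $O(\rho e^{-\rho})$. Hence
\begin{equation}\label{K}
|\alpha_i(z_1)|+\int_{\xi,\ |t-t_1|\le\rho}(V_i^2+N_i)\le C\Big[\frac1\rho+\frac\eps T\iint_{Q_{8\rho}}N^*+\mu_\xi\Big],
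\end{equation}
where
\begin{equation}\label{muxi}
\mu_\xi=\int_{Q_{4\rho}}\zeta^2\varphi(y-\xi(t))\,d\mu\le\frac CT\iint_{Q_{8\rho}}N^* .
\end{equation}

\smallskip\noindent\emph{Step 3: most curves meet little entropy production.}
Translate $z$ to the origin. For integers $|n|\le16AT+1$, choose an $i$-curve $\xi_n$ through $(n,0)$. Let $X_n$ solve $\dot X_n=\Lambda_i(\bar W)$ with $X_n(0)=n$. By \eqref{speed} and \eqref{boot}, this vector field is $C/T$-Lipschitz in $y$. So for $|t|\le2LT$,
\begin{equation}\label{gron}
\begin{gathered}
e^{-C|t|/T}\le X_{n+1}-X_n\le e^{C|t|/T},\\
|\xi_n-X_n|\le e^{C|t|/T}\Big|\int_0^t|V_i(\xi_n(t'),t')|\,dt'\Big| .
\end{gathered}
\end{equation}
By \eqref{K} with $\rho=2LT$, the integral of $V_i^2+N_i$ along $\xi_n$ over $|t|\le2LT$ is at most $C_L/T$. Thus $|\xi_n-X_n|\le C_L$, and $\sum_n\varphi(y-\xi_n(t))\le C_L$ for these times.

Now take $\rho=LT$. By \eqref{boot}, $\sum_n\mu_{\xi_n}\le C_L/T$. So all but $C_L$ of the indices satisfy $\mu_{\xi_n}\le1/(LT)$. For these indices, \eqref{K}, \eqref{boot} and $\eps=L^{-3}$ give
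\[
\int_{\xi_n,\ |t|\le LT}(V_i^2+N_i)\le\frac C{LT}.
\]
Then \eqref{gron} gives $|\xi_n-X_n|\le C_A$ for $|t|\le8AT$.

The strips between consecutive $X_n$ cover $Q_{8AT}$. By \eqref{harnack}, each strip with such an index contributes at most $C_A/(LT)$ to $\iint_{Q_{8AT}}N_i$. Each exceptional strip contributes at most $C_L/T$. We do this for $i=1,2$ and use \eqref{Zsmall}:
\begin{equation}\label{Nsmall}
\iint_{Q_{8AT}}N^*\le\frac{C_A}L+\frac{C_L}T+C_L\delta^{1/2}\le\frac{2C_A}L,
\end{equation}
provided $\delta$, and then $\ell$, are small.

\smallskip\noindent\emph{Step 4: conclusion.}
Apply \eqref{K} and \eqref{muxi} with $\rho=AT$ and $z_1=z$, and apply Lemma \ref{en}. By \eqref{Nsmall},
\[
T\big(|\alpha_1|+|\alpha_2|+N\big)(z)\le\frac CA+\frac{C_A}L .
\]
Also $|\partial_y\bar W_i|\le|\alpha_i|+C\delta^{3/4}P$. With the last bound in \eqref{Zsmall}, we obtain
\[
1=\mathcal M(D)\le\frac CA+\frac{C_A}L+C_L\delta^{1/4}.
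\]
This is false when $A$, $L$ and $\delta$ are chosen in the stated order.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{full}]
We use two classical facts, both local in domains of determinacy. First, $C^1$ data have a $C^1$ solution, which continues as long as its gradient is bounded and its values stay in a compact set of states \cite{LiYu}. Second, an entropy solution with values in a compact set of states agrees with the Lipschitz solution having the same data \cite{DiPerna,Dafermos}.

(1) Let $\Sigma$ be the set of points near which the solution is not Lipschitz. It is closed in $\R\times[0,T)$, and by these two facts it does not meet $t=0$. Suppose that $(x_1,t_1)\in\Sigma$. Let $(x_0,t_0)$ minimize $t+|x-x_1|$ on $\Sigma$, and put
\[
\theta(x)=t_0+|x_0-x_1|-|x-x_1| .
\]
Below the graph of $\theta$ the solution is locally Lipschitz, so $S_t=0$ there. Hence $S(x,\theta(x))=S_0(x)$ near $x_0$. Proposition \ref{loc} now contradicts $(x_0,t_0)\in\Sigma$. Thus $\Sigma$ is empty and $S=S_0$. If the sound speed is bounded, every point lies in a compact domain of determinacy, and the two facts show that the solution is $C^1$.

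(2) A continuation which is continuous near $(x_*,T)$ has $S(x,T)=S_0(x)$ near $x_*$. By Proposition \ref{loc} with $\theta\equiv T$, its gradient is bounded near that point. This contradicts the hypothesis.

(3) By (1), a global continuous entropy solution is a locally Lipschitz solution of \eqref{ps}. So Theorem \ref{main} gives \eqref{mono}. Conversely, the solution in Theorem \ref{main} is locally Lipschitz for $t>0$, and therefore solves \eqref{euler} with constant $S$.
\end{proof}

\subsection{Further discussion}

Theorems \ref{main} and \ref{sharp} show that the critical constant is $1/\sqrt2$ for every pressure law in Assumption \ref{ass}. They do not decide the endpoint $K=1/\sqrt2$. Theorem \ref{sharp} is proved for data of small oscillation, which is enough for sharpness, and no entropy inequality is claimed for its solutions.

For variable entropy, Theorem \ref{full} reduces the global existence of continuous entropy solutions with bounded sound speed to that of classical solutions. It gives no criterion on the data for the latter, and weak compression can persist for all time in such flows \cite{CPZ}. Nor does it describe the set of discontinuities created at a degenerate blowup point.

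\end{document}
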